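# Stability criteria for the Euler equations, with and without a sign on the vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Domínguez and Milman characterized the $H^{-1}$-stability of approximate Euler solutions by the decay of sparse indices, uniformly in time. Their equivalence needs a sign on the vorticity. We first prove an exact sparse criterion that needs no sign and holds in every dimension. We then show that in two dimensions a lower bound on the vorticity makes compactness unnecessary. If the initial vorticities converge weakly to a Yudovich datum, the whole family converges to the Yudovich solution, with a rate, even when energy concentrates. In particular, Yudovich solutions are unique among all weak solutions whose vorticity is a measure bounded from below, with no energy inequality assumed. For vortex sheet data, every such solution has bounded vorticity outside an $O(\sqrt t)$ neighbourhood of the initial sheet for short times.

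## 1. Introduction

### 1.1 Known results

An *approximate solution family* is a sequence of divergence-free fields $u^\varepsilon$ with two properties. It is bounded in $L^\infty(0,T;L^2_{\rm loc})\cap{\rm Lip}([0,T];H^{-\kappa}_{\rm loc})$ for some $\kappa$. It also satisfies the weak Euler equations with datum $u^\varepsilon(0)$, up to an error that tends to zero for each test field. We always use weakly continuous representatives.

The family is *$H^{-1}$-stable* if the vorticities $\omega^\varepsilon$ are precompact in $C([0,T];H^{-1}_{\rm loc})$. A subsequence then converges strongly to a weak solution [LNT].

A family $\mathcal S$ of dyadic cubes is *sparse* if there are disjoint sets $E_Q\subset Q$ with $|E_Q|\ge|Q|/2$. Write $l_Q$ for the side length. For a measure $f$ on $\mathbb R^n$ put
$$s_N(f)^2=\sup_{\mathcal S}\sum_{Q\in\mathcal S,\ l_Q\le2^{-N}}l_Q^{2-n}\,|f|(Q)^2 .$$

The main theorem of Domínguez and Milman [DM, Theorem 2] states that $H^{-1}$-stability is equivalent to *sparse stability*, that is, $\sup_{\varepsilon,t}s_N(\omega^\varepsilon(t))\to0$ as $N\to\infty$. Under sparse stability with an admissible rate, they also prove that planar vanishing viscosity limits conserve energy [DM, Theorem 6].

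Their proof of necessity uses $\omega^\varepsilon\ge0$, and necessity fails without a sign. Indeed, take $0\ne a\in C_c^\infty(0,\infty)$. The steady planar solutions $k^{-1/2}a(|x|)\sin(k|x|)x^\perp$ tend to zero in $L^2$, while every index $s_N$ of their vorticities tends to infinity.

The other results to compare with are the following.

* **Compactness.** The bound $|\omega^\varepsilon|(B_r)\lesssim1/\log(1/r)$ does not imply strong convergence [DS]. For planar vanishing viscosity limits with strongly convergent data, strong convergence is equivalent to energy conservation [LMP].
* **One sign.** For planar vorticities of one sign, subsequences converge weakly to *some* weak solution [De, Sc]. This neither identifies the limit nor shows that it conserves energy.
* **Identifying the limit.** Yudovich's theorem [Yu, CS] requires both solutions to lie in his class. Weak–strong uniqueness requires an energy inequality and strongly convergent data [BDS, Ga]. The modulated energy method for point vortices, which reaches bounded vorticity in [Ro], requires convergence of the initial energy.
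* **Particle systems.** Nguyen and Serfaty [NS] recently replaced the modulated energy by a multiscale mollification metric. They prove convergence of particle systems, including planar Coulomb systems, to regular mean-field solutions. This is the work closest in spirit to Theorem B below.

### 1.2 The exact criterion without a sign

For $f\in H^{-1}(\mathbb R^n)$, replace $|f|(Q)$ by a quantity that sees cancellation:
$$\gamma_Q(f)=\sup\{|\langle f,\phi\rangle|:\ \operatorname{supp}\phi\subset3\overline Q,\ \operatorname{Lip}\phi\le1/l_Q\},$$
$$\sigma_N(f)^2=\sup_{\mathcal S}\sum_{Q\in\mathcal S,\ l_Q\le2^{-N}}l_Q^{2-n}\gamma_Q(f)^2 .$$

**Theorem A.** *For all $f\in H^{-1}(\mathbb R^n)$ and $N\ge0$, with constants depending only on $n$,*
$$\sigma_N(f)\approx\|(4^N-\Delta)^{-1/2}f\|_{L^2}.$$
*An arbitrary approximate solution family on $\mathbb R^n$ is $H^{-1}$-stable if and only if*
$$\lim_{N\to\infty}\ \sup_{\varepsilon,t}\ \sigma_N(\zeta\omega^\varepsilon_{ij}(t))=0\qquad\text{for all }\zeta\in C_c^\infty\text{ and all }i,j.$$
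*If $f$ is a measure, then $\sigma_N(f)\le Cs_N(f)$. If $f\ge0$, then also $s_N(f)\le\sigma_N(f)$.*

Thus Theorem A contains the criterion of [DM] and removes both the sign condition and the assumption that the vorticity is a measure. For $f\ge0$ it also computes every index $s_N(f)$ up to constants.

### 1.3 Stability without compactness

Let $X$ be $\mathbb R^2$ or a torus $\mathbb T^2=\mathbb R^2/P\mathbb Z^2$ with $P\ge2\pi$, and let $K$ be its Biot–Savart kernel. For a finite measure $\omega$ put
$$\mathcal N(\omega,\phi)=\frac12\iint_{x\ne y}K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,d\omega(x)\,d\omega(y).$$
If $u=K*\omega\in L^2_{\rm loc}$, then $\mathcal N(\omega,\phi)=-\int u\otimes u:\nabla\nabla^\perp\phi$ by [De, Sc]. So the Euler equations read $\frac d{dt}\langle\omega,\phi\rangle=\mathcal N(\omega,\phi)$.

Fix a continuous nondecreasing function $\Theta:[2,\infty)\to[1,\infty)$ with
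$$\Theta(p)\le p,\qquad\int_2^\infty\frac{dp}{p\,\Theta(p)}=\infty .$$
The main case is $\Theta\equiv1$, which corresponds to bounded vorticity. Set
$$L(r)=2+\log^+(1/r),\qquad\theta=\Theta\circ L,\qquad\lambda=L\theta,\qquad h(r)=r^2\theta(r).$$

Fix $M\ge1$. We call $\omega_0$ a *Yudovich datum* if $\|\omega_0\|_1\le M$ and $\|\omega_0\|_p\le M\Theta(p)$ for all $p\ge2$. By [Yu, CS], it has a global solution $\bar\omega(t)=\omega_0\circ Z_t^{-1}$, where $Z$ is the measure-preserving flow of the bounded field $\bar u=K*\bar\omega$. On the torus this solution conserves energy, as does every weak solution with vorticity in $L^\infty_tL^{3/2}_x$ [CLNS].

**Definition.** A weak-$*$ continuous curve of measures $\omega(t)$, $0\le t\le T$, is a *one-sided $\delta$-solution with datum $\omega_0$* if, for all $t$, $x$, $r>0$ and $\phi\in C_c^\infty(X)$,
$$|\omega(t)|(X)\le M,\qquad\omega(t)^-(B_r(x))\le Mh(r)+\delta,\tag{1}$$
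$$\Big|\langle\omega(t)-\omega_0,\phi\rangle-\int_0^t\mathcal N(\omega(s),\phi)\,ds\Big|\le\delta\|\phi\|_{C^3}.\tag{2}$$

The positive part is only required to have bounded mass, and the energy may be infinite. The bound on the negative part holds whenever $\omega\ge-M/\pi$. Smooth Euler solutions and Navier–Stokes solutions inherit such a lower bound from their data.

**Theorem B (main result).** *There are $\delta_0>0$ and $\eta=\eta(\delta)$, depending only on $M,T,\Theta$, with $\eta\to0$ as $\delta\to0$, such that the following holds. Let $0<\delta\le\delta_0$, let $\omega$ be a one-sided $\delta$-solution with Yudovich datum $\omega_0$, and let $u=K*\omega$. Then for all $t\le T$ and $x\in X$,*
$$|\omega(t)|(B_r(x))\le113M\,h(r)\qquad(r\ge\eta),$$
$$|\langle\omega(t)-\bar\omega(t),f\rangle|\le\eta\|f\|_{C^4}\qquad(f\in C_c^\infty),$$
$$\|u(t)-\bar u(t)\|_{L^p(B_1(x))}\le C_{p,M}\,\eta^{2/p-1}\qquad(1\le p<2).$$
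*If $\Theta\equiv1$, then $\eta\le CM^2\delta^{\,c\exp(-CM^2T)}$ with absolute constants $c,C>0$.*

**Corollary 1 (approximate solutions).** *Let $u^\varepsilon$ be a mean-zero approximate solution family on $\mathbb T^2$ that satisfies (1) with $\delta=\delta_\varepsilon\to0$. Suppose that $u^\varepsilon(0)\rightharpoonup u_0$ weakly and that $\operatorname{curl}u_0$ is a Yudovich datum. Then the whole family converges in $L^\infty_tL^p_x$, for every $p<2$, to the energy-conserving solution $\bar u$. Moreover, uniformly in $t$,*
$$\|u^\varepsilon(t)-\bar u(t)\|_2^2=\|u^\varepsilon(t)\|_2^2-\|u_0\|_2^2+o(1).$$

Compared with [DM], compactness at all times is replaced by a condition on the weak limit at one time. The limit is identified, and it conserves energy whatever the approximation scheme.

**Corollary 2 (unconditional uniqueness).** *Let $u\in L^\infty(0,T;L^2(\mathbb T^2))$ be a weak solution with $\operatorname{curl}u\ge-M$ in the sense of distributions. Suppose that $\operatorname{curl}u(t_0)$ is bounded, or is a Yudovich datum, for one $t_0\in[0,T]$. Then $u$ is the Yudovich solution on all of $[0,T]$.*

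**Corollary 3 (point vortices).** *Let $\omega=\sum a_i\delta_{x_i(t)}$ be a point vortex system with $a_i>0$ and $\sum a_i\le M$. Then Theorem B applies with $\delta=\|\omega(0)-\omega_0\|_{(C^3)^*}$. No assumption on the initial energy or on the separation of the vortices is needed.*

The argument is local, so it also applies to vortex sheets.

**Theorem C.** *Let $\omega$ be a weak-$*$ continuous curve of measures that satisfies (2) with $\delta=0$. Assume $|\omega(t)|(X)\le M$ and $\omega(t)\ge-M$ for all $t$. Let $S$ be closed and suppose that $\omega_0\le M$ on $X\setminus S$. Then $\omega(t)$ is a function with $|\omega(t)|\le M$ on*
$$\{x:\ \operatorname{dist}(x,S)>C_M\max(\sqrt t,t)\}.$$

### 1.4 Sharpness and scope

* The one-sided bound cannot be dropped. There are nonzero weak solutions with zero datum and vorticity in $L^\infty_tL^p_x$ for some $p>1$ [BCK, Theorem 1.3].
* The Yudovich condition cannot be relaxed to $\omega_0\in\bigcap_{p<\infty}L^p$. The preprint [Co] gives two solutions from one nonnegative datum in this class.
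* Convergence can fail for $p=2$, so Corollary 1 covers families that are not sparse stable. See Section 5.

We do not decide whether Delort's solutions from a true vortex sheet conserve energy. Theorem C only confines their singular part.

## 2. Proof of Theorem A

Constants in this section depend only on $n$, and $\mathcal M$ is the uncentred maximal operator. Both sides of the norm equivalence scale in the same way, so we take $N=0$.

**Upper bound.** Write $f=f_0+\operatorname{div}f_1$, where $H=|f_0|+|f_1|$ satisfies $\|H\|_2\le C\|f\|_{H^{-1}}$. If $l_Q\le1$, then $\gamma_Q\le Cl_Q^{-1}\int_{3Q}H$. Hence
$$l_Q^{2-n}\gamma_Q^2\le C\int_{E_Q}(\mathcal MH)^2 .$$
Summing over a sparse family gives $\sigma_0(f)\le C\|f\|_{H^{-1}}$.

**Lower bound.** We use the classical method of Lipschitz truncation. Let $g\in C_c^\infty$ and put
$$F=|g|+|\nabla g|,\qquad G=\mathcal MF,\qquad\Omega_k=\{G>b^k\}\quad(k\in\mathbb Z),$$
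where $b=b(n)\ge2$ is fixed below. The sets $\Omega_k$ are bounded and open.

We have $|g|\le G$ and $|g(x)-g(y)|\le C|x-y|(G(x)+G(y))$; see [Ha]. So $g|_{\Omega_k^c}$ has an extension $g_k$ with $|g_k|\le b^k$ and $\operatorname{Lip}g_k\le Cb^k$. The differences $d_k=g_{k+1}-g_k$ vanish off $\Omega_k$, and therefore
$$\operatorname{Lip}d_k\le Cb^k,\qquad|d_k|\le Cb^k\min\{1,\operatorname{dist}(\cdot,\Omega_k^c)\}.$$

Take the dyadic Whitney decomposition of $\Omega_k$ and subdivide the cubes of side larger than one into unit cubes. Call the result $\mathcal W_k$. Let $\{\chi_Q\}_{Q\in\mathcal W_k}$ be the usual partition of unity on $\Omega_k$. It has bounded overlap, $\operatorname{supp}\chi_Q\subset\frac98Q$ and $|\nabla\chi_Q|\le C/l_Q$. Then $\operatorname{Lip}(d_k\chi_Q)\le Cb^k$.

Since $\sum_kb^k1_{\Omega_k}\le2G\in L^2$, the expansion $g=\sum_k\sum_{Q\in\mathcal W_k}d_k\chi_Q$ converges in $H^1$. Thus
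$$|\langle f,g\rangle|\le C\sum_k\sum_{Q\in\mathcal W_k}b^kl_Q\gamma_Q .$$

The unit cubes are disjoint, hence sparse. They contribute at most $C\sum_{l_Q=1}\gamma_Q\inf_QG\le C\sigma_0(f)\|G\|_2$.

A cube $Q\in\mathcal W_k$ with $l_Q<1$ lies within distance $Cl_Q$ of $\Omega_k^c$. Hence $\int_{3Q}F\le Cb^k|Q|$, and $G\le\max\{\mathcal M(F1_{3Q}),Cb^k\}$ on $Q$, with $C$ independent of $b$. For large $b$, the weak $(1,1)$ inequality gives $|Q\cap\Omega_{k+1}|\le|Q|/3$.

The sets $Q\setminus\Omega_{k+1}$ are pairwise disjoint. So these cubes, taken over all $k$, are distinct and form a sparse family. By Cauchy–Schwarz they contribute at most
$$C\sigma_0(f)\Big(\sum_kb^{2k}|\Omega_k|\Big)^{1/2}\le C\sigma_0(f)\|G\|_2 .$$
As $\|G\|_2\le C\|g\|_{H^1}$, we obtain $\|f\|_{H^{-1}}\le C\sigma_0(f)$.

**The criterion.** The set $\{\zeta\omega^\varepsilon_{ij}(t)\}_{\varepsilon,t}$ is bounded in $H^{-1}$, and its elements have a common compact support. By Rellich's theorem it is precompact if and only if its Fourier tails are uniformly small in $H^{-1}$. This is equivalent to $\int|\hat f|^2(4^N+|\xi|^2)^{-1}d\xi\to0$ uniformly on the set, and so to the stated condition.

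Precompactness of this set is necessary for $H^{-1}$-stability. It is sufficient by Arzelà–Ascoli, because on a compact subset of $H^{-1}$ the Lipschitz bound in $H^{-\kappa-1}$ gives equicontinuity in $H^{-1}$.

**Comparison with $s_N$.** If $f\ge0$, testing with $(1-\operatorname{dist}(\cdot,Q)/l_Q)^+$ gives $f(Q)\le\gamma_Q(f)$. For any measure,
$$\gamma_Q(f)\le C\sum_{e\in\{-1,0,1\}^n}|f|(Q+l_Qe).$$
Let $\mathcal S$ be sparse and fix $e$. The cubes $Q+l_Qe$, $Q\in\mathcal S$, contained in a dyadic cube $R$ have total volume at most $2|3R|$. A family with this Carleson property is a union of a bounded number of sparse families [LN, §6]. Hence $\sigma_N\le Cs_N$. ∎

## 3. Propagation of a Morrey bound

If $|\omega|(B_\ell)\lesssim\ell^2$, then interactions at distances below $\ell$ act on test functions as a second-order term with coefficient $O(\ell^2)$. This holds however much energy those scales carry. Up to this term, $\omega$ is transported by a smooth incompressible field. That gives upper bounds on local averages of $\omega$, and (1) turns them back into bounds on $|\omega|$. The argument closes if $\ell$ grows faster than the flow distorts lengths.

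The symmetrization is due to Delort and Schochet [De, Sc]. Its use with localized test functions is familiar from vorticity confinement estimates [Ma].

### 3.1 Preliminaries

From now on $C$ denotes absolute constants, and balls are closed. We will use
$$r^2\le h(r),\qquad h(ar)\le a^2h(r)\ \ (a\ge1),\qquad r\lambda(r)\le rL(r)^2\le4\ \ (r\le1).$$

Fix a smooth radial function $0\le\chi\le1$ that equals $1$ on $B_{1/2}$ and has support exactly $B_1$. For $0<\ell,r\le1$ set
$$K_\ell(z)=K(z)-\chi(z/\ell)\frac{z^\perp}{2\pi|z|^2},\qquad f_{x,r}=\chi\Big(\frac{\cdot-x}{2r}\Big).$$
The kernel $K_\ell$ is smooth, odd and divergence free. It satisfies $|\nabla^jK_\ell(z)|\le C(|z|+\ell)^{-1-j}$ for $0\le j\le4$. By scaling, these constants do not depend on the period $P$.

Split $K=K_\ell+(K-K_\ell)$ in $\mathcal N$. The integrand coming from $K-K_\ell$ is bounded by $C\|\nabla^2\phi\|_\infty$. It vanishes unless $|x-y|\le\ell$ and one of $x,y$ lies in $\operatorname{supp}\phi$. Therefore
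$$|\mathcal N(\omega,\phi)-\langle\omega,(K_\ell*\omega)\cdot\nabla\phi\rangle|\le C\|\nabla^2\phi\|_\infty\,|\omega|(\operatorname{supp}\phi)\sup_{y\in\operatorname{supp}\phi}|\omega|(B_\ell(y)).\tag{3}$$

**Lemma 1.** *Let $0<\ell\le1$ and $x\in X$. Suppose that $|\mu|(X)\le a$ and $|\mu|(B_\rho(x))\le ah(\rho)$ for all $\rho\ge\ell$. Then*
$$\int_{B_\rho(x)}\frac{d|\mu|(y)}{|x-y|+\ell}\le Ca\rho\lambda(\rho)\qquad(\ell\le\rho\le1),$$
$$\int_X\frac{d|\mu|(y)}{(|x-y|+\ell)^{1+j}}\le Ca\lambda(\ell)\ell^{1-j}\qquad(1\le j\le4).$$
*In particular, $|K_\ell*\mu(x)|\le Ca$ and $|\nabla^jK_\ell*\mu(x)|\le Ca\lambda(\ell)\ell^{1-j}$.*

*Proof.* Decompose into dyadic annuli, down to radius $\ell$. Since $\theta\le L$, the first integral is at most $Ca\sum_{i\ge0}2^{-i}\rho L(2^{-i}\rho)\le Ca\rho L(\rho)$. In the second integral, $B_1(x)$ splits into at most $CL(\ell)$ pieces. Each contributes at most $Ca\theta(\ell)\ell^{1-j}$, and the exterior of $B_1(x)$ contributes at most $a$. ∎

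Put
$$A=113M,\qquad\Lambda=C_*A^2,\qquad V=9\Lambda .$$
Here $C_*$ is a large absolute constant, and the constants $C$ below do not depend on it. A *scale function* is a solution, with values in $(0,1]$, of
$$\dot\ell=\Lambda\,\ell\,\lambda(\ell).\tag{4}$$
Scale functions are increasing, do not cross, and satisfy $\dot\ell\le4\Lambda$. The hypothesis on $\Theta$ says that $\int_0dr/(r\lambda(r))=\infty$. Hence, for small $\ell(0)$, the solution exists on $[0,T]$, and $\ell(T)\to0$ as $\ell(0)\to0$.

Let $\ell_*$ be the scale function with $\ell_*(0)=\delta^{1/8}$. In the rest of this section $\omega$ is a one-sided $\delta$-solution, and $\delta>0$ is small in terms of $M,T,\Theta$.

### 3.2 Transported test functions

Let $t\le T$ and $\ell_*(t)\le r\le1$. Let $\ell$ be the scale function on $[0,t]$ with $\ell(t)=r$, so that $\ell\ge\ell_*$. Put
$$v(s)=K_{\ell(s)}*\omega(s),\qquad J(s)=(r/\ell(s))^{1/6}.$$
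The field $v$ is divergence free. It is bounded and continuous in $(s,x)$, and so is each of its spatial derivatives. Given $f\in C_c^\infty(X)$, let $\phi$ solve
$$\partial_s\phi+v\cdot\nabla\phi=0,\qquad\phi(t)=f.$$

**Lemma 2.** *Assume that*
$$|\omega(s)|(B_\rho(y))\le16Ah(\rho)\qquad\text{for }s\le t,\ y\in\operatorname{supp}\phi(s),\ \rho\ge\ell(s).\tag{5}$$
*Let $F=\sum_{j=1}^4r^{j-1}\|\nabla^jf\|_\infty$ and $m(s)=|\omega(s)|(\operatorname{supp}\phi(s))$. Then*
$$\exp\int_s^t\sup_{\operatorname{supp}\phi(\tau)}|\nabla v(\tau)|\,d\tau\le J(s),\tag{6}$$
$$|\langle\omega(t),f\rangle-\langle\omega_0,\phi(0)\rangle|\le\frac{CAF}{\Lambda L(r)}\int_0^tJm\,\dot\ell\,ds+\delta\|f\|_{C^3}+CMTFr\,\delta^{3/8}.\tag{7}$$

*Proof.* By (5) and Lemma 1, $|\nabla^jv|\le CA\lambda(\ell)\ell^{1-j}$ on $\operatorname{supp}\phi$ for $1\le j\le4$. By (4), for $C_*$ large,
$$\exp\Big(CA\int_s^t\lambda(\ell)\,d\tau\Big)=(r/\ell(s))^{CA/\Lambda}\le J(s).$$
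This proves (6).

Differentiate the transport equation $j$ times and integrate along characteristics:
$$\|\nabla^j\phi(s)\|_\infty\le\|\nabla^jf\|_\infty+CA\int_s^t\lambda(\ell(\tau))\sum_{i=1}^j\ell(\tau)^{i-j}\|\nabla^i\phi(\tau)\|_\infty\,d\tau .$$
Multiply by $\ell(s)^{j-1}$, use $\ell(s)\le\ell(\tau)\le r$, and sum over $1\le j\le4$. Gronwall's inequality gives
$$\|\nabla^j\phi(s)\|_\infty\le FJ(s)\,\ell(s)^{1-j}\qquad(1\le j\le4).\tag{8}$$

Let $R(s)$ be the functional inside the absolute value in (2). Then $\omega(s)-R(s)=\omega_0+\int_0^s\mathcal N(\omega,\cdot)$, and the product rule gives
$$\langle\omega(t),f\rangle-\langle\omega_0,\phi(0)\rangle=\int_0^t\big[\mathcal N(\omega,\phi)-\langle\omega,v\cdot\nabla\phi\rangle\big]ds+\langle R(t),f\rangle+\int_0^t\langle R,v\cdot\nabla\phi\rangle\,ds .$$
By (3), (5) and (8), the bracket is bounded by $CAFJm\,\ell\theta(\ell)$. Also
$$\ell\theta(\ell)=\frac{\dot\ell}{\Lambda L(\ell)}\le\frac{\dot\ell}{\Lambda L(r)} .$$
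This gives the first term in (7). The second term comes from (2).

For the third, use $\|\nabla^iv\|_\infty\le CM\ell^{-1-i}$ and $\|\nabla^j\phi\|_\infty\le Fr\ell^{-j}$. These give $\|v\cdot\nabla\phi\|_{C^3}\le CMFr\ell^{-5}$, and $\ell\ge\delta^{1/8}$. ∎

### 3.3 The key estimate

Let $S\subset X$ be closed and put $D_t=\{x:\operatorname{dist}(x,S)>3+Vt\}$. If $S$ is empty, then $D_t=X$.

**Proposition 3.** *Assume that*
$$|\omega_0|(E)\le100Mh(r)\qquad\text{whenever }E\subset X\setminus S,\ |E|\le4\pi r^2,\ 0<r\le1.\tag{9}$$
*Then*
$$|\omega(t)|(B_r(x))\le Ah(r)\qquad\text{for }t\le T,\ x\in D_t,\ r\ge\ell_*(t).\tag{10}$$

*Proof.* Say that $(P_b)$ holds at time $t$ if
$$\langle\omega(t),f_{x,r}\rangle\le bMh(r)\qquad\text{for all }x\in D_t,\ \ell_*(t)\le r\le1.$$
By (2) and (9), $(P_{102})$ holds at time $0$, because $C\delta r^{-3}\le r^2$ for $r\ge\delta^{1/8}$.

*Step 1: $(P_{103})$ at time $t$ implies (10) at time $t$.* For $r\le1$, (1) gives
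$$|\omega|(B_r(x))\le\langle\omega,f_{x,r}\rangle+2\omega^-(B_{2r}(x))\le103Mh(r)+8Mh(r)+2\delta\le Ah(r).$$
For $r>1$, use the mass bound.

*Step 2: a short time step.* For $r\ge\delta^{1/8}$, (2) gives
$$|\langle\omega(t)-\omega(t_0),f_{x,r}\rangle|\le CM^2r^{-2}|t-t_0|+C\delta r^{-3}\le r^2,$$
provided that $|t-t_0|\le\tau_0:=c\,\delta^{1/2}M^{-2}$ with a small absolute constant $c$. The sets $D_t$ decrease and $\ell_*$ increases. So $(P_{102})$ on $[0,t_0]$ implies $(P_{103})$ on $[0,\min(t_0+\tau_0,T)]$.

*Step 3: $(P_{103})$ on $[0,t]$ implies $(P_{102})$ at time $t$.* Fix $x\in D_t$ and $\ell_*(t)\le r\le1$. Use the construction of §3.2 with $f=f_{x,r}$. Let $Y_s$ be the flow of $v$ with $Y_t=\mathrm{id}$, so that $\operatorname{supp}\phi(s)=Y_s(B_{2r}(x))$. We claim that
$$|Y_s(y)-x|\le V(t-s)+3\ell(s)\qquad\text{for }y\in B_{2r}(x),\ 0\le s\le t.\tag{11}$$

The inequality is strict at $s=t$. Since $B_{V(t-s)}(x)\subset D_s$, whenever (11) holds there is $z\in D_s$ within distance $3\ell(s)$ of $Y_s(y)$. For $\rho\ge\ell(s)$, Step 1 then gives
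$$|\omega(s)|(B_\rho(Y_s(y)))\le|\omega(s)|(B_{4\rho}(z))\le16Ah(\rho).$$
By Lemma 1, $|v(s,Y_s(y))|\le CA\le\Lambda$. Thus, if (11) holds on $[s,t]$, then
$$|Y_s(y)-x|\le2r+\Lambda(t-s)\le2\ell(s)+9\Lambda(t-s),$$
where we used $r\le\ell(s)+4\Lambda(t-s)$. This is strictly stronger than (11). By continuity, (11) holds on $[0,t]$, and so does (5).

By (6), $Y_s$ is $J(s)$-Lipschitz on the convex set $B_{2r}(x)$. Hence $\operatorname{supp}\phi(s)\subset B_{2J(s)r}(Y_s(x))$, and (5) gives $m(s)\le64AJ(s)^2h(r)$. Moreover $F\le C/r$ and
$$\int_0^tJ^3\dot\ell\,ds\le\int_0^r(r/\ell)^{1/2}d\ell=2r .$$
Insert these bounds into (7), and recall that $\Lambda=C_*A^2$ and $r\ge\delta^{1/8}$. For $C_*$ large we obtain
$$\langle\omega(t),f_{x,r}\rangle\le\langle\omega_0,\phi(0)\rangle+\frac{h(r)}{L(r)}+C(1+MT)\,\delta^{1/8}r^2.\tag{12}$$

We have $0\le\phi(0)\le1$. The support of $\phi(0)$ has area $4\pi r^2$, since $v$ is divergence free, and it misses $S$ by (11). So (9) bounds the first term on the right of (12) by $100Mh(r)$. For small $\delta$, each of the other two terms is at most $h(r)$. This proves $(P_{102})$ at time $t$.

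Steps 2 and 3 extend $(P_{102})$ to $[0,T]$ in finitely many time steps. Step 1 then gives (10). ∎

## 4. Proofs of Theorems B and C and of the corollaries

### Proof of Theorem B

Take $S=\emptyset$. If $|E|\le4\pi r^2$, Hölder's inequality with $p=L(r)$ gives
$$|\omega_0|(E)\le M\theta(r)(4\pi r^2)^{1-1/p}\le4\pi e^2Mh(r)\le100Mh(r).$$
So (9) holds, and (10) holds for all $x\in X$. Since $\bar\omega(t)$ is a rearrangement of $\omega_0$, we also have $|\bar\omega(t)|(B_r(x))\le Ah(r)$ for all $r>0$.

Let $v(t)=K_{\ell_*(t)}*\omega(t)$, and let $W_t$ be its flow with $W_0=\mathrm{id}$. Put $\tilde\omega(t)=\omega_0\circ W_t^{-1}$ and $\ell_1=\ell_*(T)$. Apply Lemma 2 with $r=\ell_*(t)$. Here $\phi(0)=f\circ W_t$, $m\le M$ and $F\le C\|f\|_{C^4}$. For small $\delta$ we get
$$|\langle\omega(t)-\tilde\omega(t),f\rangle|\le C\ell_1\|f\|_{C^4}.\tag{13}$$
By approximation in $C^4$, this also holds for the components of $K_\rho(x-\cdot)$, for every $0<\rho\le1$.

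Let $\rho(t)$ be the scale function with $\rho(0)=\ell_1^{1/6}$. It is defined on $[0,T]$ for small $\delta$. Suppose that $\|W_t-Z_t\|_\infty\le\rho=\rho(t)$ at some time $t$, and let $|x-x'|\le\rho$. Write
$$\begin{aligned}v(x)-\bar u(x')={}&(K_{\ell_*(t)}-K_\rho)*\omega(x)+K_\rho*(\omega-\tilde\omega)(x)\\&+\int\big[K_\rho(x-W_t(y))-K_\rho(x'-Z_t(y))\big]\omega_0(y)\,dy\\&+(K_\rho-K)*\bar\omega(x').\end{aligned}$$

* The first and last terms are at most $CA\rho\lambda(\rho)$, by the first estimate of Lemma 1. For the last term, let $\ell\to0$ in that estimate.
* The second term is at most $C\ell_1\rho^{-5}\le C\rho$, by (13).
* In the third term, the bracket is at most $C\rho\,(|x'-Z_t(y)|+\rho)^{-2}$. Lemma 1 applied to $\bar\omega$ bounds this term by $CA\rho\lambda(\rho)$.

Altogether, for $C_*$ large,
$$|v(t,x)-\bar u(t,x')|\le\Lambda\rho\lambda(\rho)=\dot\rho(t).\tag{14}$$
As long as $\|W_t-Z_t\|_\infty\le\rho(t)$, integrating (14) along the two flows gives the better bound $\rho(t)-\rho(0)$. By continuity, the bound holds on $[0,T]$.

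Taking $x=x'$ in (14) now gives $\|v-\bar u\|_\infty\le C\Lambda\rho(T)^{1/2}$. In addition,
$$\|u-v\|_p\le M\|K-K_{\ell_*(t)}\|_p\le C_pM\ell_1^{2/p-1},$$
$$|\langle\omega-\bar\omega,f\rangle|\le C(\ell_1+M\rho(T))\|f\|_{C^4}.$$
The three estimates of the theorem follow with $\eta=C\Lambda\rho(T)^{1/2}$, which tends to zero with $\delta$.

If $\Theta\equiv1$, then (4) gives $L(\ell(t))=e^{-\Lambda t}L(\ell(0))$. Hence $\ell(T)\le e^2\ell(0)^{\exp(-\Lambda T)}$. Applying this to $\ell_*$ and then to $\rho$ yields $\eta\le C\Lambda\,\delta^{\exp(-2\Lambda T)/96}$. ∎

### Proof of Theorem C

Take $\Theta\equiv1$ and use $\pi M$ in place of $M$ in Section 3. Then $\omega$ is a one-sided $\delta$-solution for every $\delta>0$, and (9) holds. Letting $\delta\to0$ in (10) shows that $\omega(t)$ has a bounded density on the open set $D_t$.

Let $M_0$ be the essential supremum of $\omega_0$ on $X\setminus S$. In (12), the function $\phi(0)\ge0$ is supported off $S$ and has the same integral as $f_{x,r}$. Letting $\delta\to0$ gives
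$$\langle\omega(t),f_{x,r}\rangle\le M_0\int f_{x,r}+\frac{r^2}{L(r)}\qquad(x\in D_t,\ 0<r\le1).$$
Divide by $\int f_{x,r}\ge\pi r^2$ and let $r\to0$ at a Lebesgue point. We get $\omega(t)\le M_0$ almost everywhere on $D_t$. This proves the theorem for $t\ge1$, with $C_M=3+V$.

For $0<t<1$, apply this conclusion at time $s=1$ to the rescaled solution $t\,\omega(ts,\sqrt t\,x)$. It has the same mass and is bounded below by $-M$. Off $S/\sqrt t$, its datum is at most $tM_0\le M$. On the torus its period is $P/\sqrt t\ge2\pi$. Scaling back gives $\omega(t)\le M_0$ wherever $\operatorname{dist}(x,S)>(3+V)\sqrt t$. ∎

### Proof of Corollary 1

Let $R^\varepsilon(t)$ be the functional in (2), with $\omega_0=\operatorname{curl}u_0$. By (1), it is uniformly bounded in $(C^2)^*$.

For each smooth $\phi$, the functions $t\mapsto\langle R^\varepsilon(t),\phi\rangle$ are equi-Lipschitz. They tend to zero as distributions in $t$. This follows from weak consistency, tested with fields $a(t)\nabla^\perp\phi$, and from the weak convergence of the data. So they tend to zero uniformly in $t$.

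The unit ball of $C^3(\mathbb T^2)$ is precompact in $C^2$. Hence (2) holds with an error that tends to zero, and Theorem B applies.

Finally, $\bar u$ is bounded, so $\langle u^\varepsilon(t),\bar u(t)\rangle\to\|\bar u(t)\|_2^2=\|u_0\|_2^2$ uniformly in $t$. Expanding the square gives the last assertion. ∎

### Proof of Corollary 2

Remove the constant mean of $u$ by a Galilean transformation. For every $t$, the distribution $\omega(t)+M$ is a nonnegative measure of mass $M|\mathbb T^2|$. After enlarging $M$, the vorticity on $[t_0,T]$ is therefore a one-sided $\delta$-solution for every $\delta>0$. Theorem B gives $\omega=\bar\omega$ there.

For $t<t_0$, apply the same argument to $\omega(t_0-t,x_1,-x_2)$. This is again a solution, with the same lower bound. ∎

### Proof of Corollary 3

Condition (1) holds because $\omega^-=0$. The equations $\dot x_i=\sum_{j\ne i}a_jK(x_i-x_j)$ and the oddness of $K$ give $\frac d{dt}\langle\omega,\phi\rangle=\mathcal N(\omega,\phi)$. So the only error in (2) is the initial one. ∎

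## 5. Families covered by Theorem B that are not sparse stable

Take $P=2\pi$. Let $\psi\ge0$ be a smooth radial function of integral one, supported in $B_1$, and write $\psi_a=a^{-2}\psi(\cdot/a)$. Put $a=1/k$ and $b=e^{-k^2}/k$, and define
$$\omega_k=k^{-2}\sum_z(\psi_b-\psi_a)(\cdot-z),$$
where $z$ runs over the $k^2$ points of $(2\pi/k)\mathbb Z^2$ in the torus.

Each summand is radial and has integral zero. Its velocity is therefore a circular flow supported in $B_a(z)$. These balls are disjoint, so $u_k=K*\omega_k$ is a smooth steady Euler solution. We have $\omega_k\ge-\|\psi\|_\infty$, $\|\omega_k\|_1\le2$ and $\omega_k\rightharpoonup0$, while
$$\|u_k\|_2^2=k^2\cdot k^{-4}\Big(\frac1{2\pi}\log\frac ab+O(1)\Big)\longrightarrow\frac1{2\pi}.$$
Thus Corollary 1 applies with $\bar u=0$, but no subsequence converges in $L^2$. The family is neither $H^{-1}$-stable nor sparse stable.

For $r\le1$ we also have
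$$|\omega_k|(B_r(x))\le Cr^2+Ck^{-2}\min(1,r^2/b^2)\le C/L(r).$$
So the concentration at the endpoint of the DiPerna–Majda gap, found in [DS] for mixed signs, also occurs under a uniform lower bound on the vorticity.
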